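# Cutoff with a bounded window for lattice spin systems throughout the high-temperature phase

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider Glauber dynamics on $(\mathbb Z/n\mathbb Z)^d$ for a finite-range spin system without hard constraints. We assume only that the interaction can be joined to infinite temperature through weakly mixing interactions. We prove a uniform logarithmic Sobolev inequality, and cutoff at time $\frac{d}{2\lambda}\log n+O(\log\log n)$ with a window of order one. Neither monotonicity nor strong spatial mixing is used. In particular, the ferromagnetic Potts model has cutoff for every $q$, every $d\ge2$ and every $\beta<\beta_c(q,d)$.

## 1. Introduction

### Setting and results

Fix $d\ge1$, $q\ge2$ and $R\ge1$. Distances are in the sup-norm. Write $\Lambda_r=[-r,r]^d\cap\mathbb Z^d$, write $B_r(x)$ for the ball of radius $r$ about $x$, and write $A^{+w}$ for the $w$-neighbourhood of $A$.

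An *interaction* is a function $\phi:[q]^{\Lambda_R}\to\mathbb R$, so interactions form a finite-dimensional space. Let $\phi_x$ be the translate of $\phi$ to $x$. The weight $\exp\sum_x\phi_x$ defines Gibbs measures $\mu^\tau_\Lambda$ in finite sets $\Lambda\subset\mathbb Z^d$ with boundary condition $\tau$. It also defines a Gibbs measure $\mu_n$ on $\mathbb T_n=(\mathbb Z/n\mathbb Z)^d$ for $n>2R$.

Let $\|\cdot\|_A$ be total variation distance between marginals on $A$, and put
$$\delta_\phi(r,L)=\max_{\tau,\tau'}\|\mu^\tau_{\Lambda_L}-\mu^{\tau'}_{\Lambda_L}\|_{\Lambda_r},$$
with the value $1$ if $L<r$. Define
$$\mathcal W=\{\phi:\ \delta_\phi(r,Kr)\to0\text{ as }r\to\infty,\text{ for some integer }K\ge2\}.$$
This is weak spatial mixing with no prescribed rate. The *high-temperature phase* $\mathcal H$ is the connected component of $\mathcal W$ containing $0$.

In Glauber dynamics on $\mathbb T_n$, each spin is resampled at rate one from its conditional law. Write $E_A,\operatorname{Var}_A,\operatorname{Ent}_A$ for expectation, variance and entropy given the spins outside $A$. The Dirichlet form is $\mathcal E(f)=\sum_x\mu_n[\operatorname{Var}_xf]$. Let $\lambda_n$ be the spectral gap, and let $t_n(\varepsilon)$ be the worst-case total variation mixing time.

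**Theorem 1.** Let $\phi\in\mathcal H$. There is $C=C(\phi)$ such that the following hold.

1. $\operatorname{Ent}_{\mu_n}(f^2)\le C\mathcal E(f)$ for all $n$ and $f$.
2. The limit $\lambda=\lim_n\lambda_n$ exists and is positive. For $\varepsilon\in(0,1)$ and all large $n$,
$$\Big|t_n(\varepsilon)-\frac d{2\lambda}\log n\Big|\le C\log\log n.$$
3. For $\varepsilon\in(0,\frac12)$ and all large $n$,
$$t_n(\varepsilon)-t_n(1-\varepsilon)\le C\log(1/\varepsilon).$$

Logarithmic mixing stops at the boundary of $\mathcal H$.

**Theorem 2.** The sets $\mathcal W$ and $\mathcal H$ are open. If $\phi\in\partial\mathcal H$, then $\limsup_n t_n(1/4)/n>0$. Every $\phi\in\mathcal H$ has exponential weak mixing: for all finite $\Lambda$, all $\tau,\tau'$ and all $A$ with $A^{+w}\subset\Lambda$,
$$\|\mu_\Lambda^\tau-\mu_\Lambda^{\tau'}\|_A\le C|A|e^{-cw}.\tag{1}$$

**Corollary 3.** In every dimension $d\ge2$, Theorem 1 applies to the ferromagnetic $q$-state Potts model at every $\beta<\beta_c(q,d)$. It also applies to the ferromagnetic Ising model at every $\beta$ and every field $h\ne0$.

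*Proof.* The Potts model has exponential weak mixing on $[0,\beta_c)$ by Duminil-Copin, Raoufi and Tassion [DRT]; see [Sp, §1.1.2] for the deduction. The Ising model has exponential weak mixing whenever $h\neq0$ [CD, Ott]. For it, use the path $(0,0)\to(0,h)\to(\beta,h)$. ∎

### Previous results

*Cutoff.* Lubetzky and Sly proved cutoff and its location for the Ising model under strong spatial mixing [LS1]. They later obtained a bounded window for the zero-field Ising model at all $\beta<\beta_c$ [LS3]. Both proofs use monotonicity. For non-monotone systems, including the Potts model, they proved cutoff with window $O(\log\log n)$ at sufficiently high temperature [LS2]. Yang and Sly [YS] recently obtained a bounded window and the location for the Potts model, again at sufficiently high temperature.

*Mixing.* Strong spatial mixing gives a uniform log-Sobolev inequality [SZ, MO]. In the plane, exponential weak mixing implies strong mixing on squares [MOS]. For $d,q\ge3$, strong mixing is expected to fail in part of the subcritical Potts phase [GS]. Exponential weak mixing suffices for monotone dynamics [MO], including random-cluster dynamics [GS].

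Without monotonicity, Yin and Khemani [YK] recently proved a uniform *spectral gap* along paths that start at a product measure and have sufficiently fast point-to-set decay of correlations. This covers the subcritical Potts model. It yields mixing time $O(n^d)$, and they note that a gap does not prove logarithmic mixing. See also [BGPZ] for Potts dynamics up to the uniqueness threshold on random regular graphs.

### What is new

The main new result is cutoff, with its location and a bounded window, in the whole phase. To my knowledge, cutoff with any window up to $\beta_c$ was open for the Potts model with $q\ge3$, even for $d=2$. Theorem 1(1) strengthens the gap of [YK], for classical translation-invariant systems, to a log-Sobolev inequality. Our hypothesis requires no rate of mixing and no uniformity along the path.

We make no claim about hard constraints, or about cutoff in other components of $\mathcal W$, should any exist.

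### Method

Our focus on weak mixing follows Anand and Jerrum [AJ], and our method has parallels with their perfect sampler. That sampler works under weak mixing by combining two ideas. Its updates are *lazy*: they inspect a larger region only with the small probability that this region matters. Its recursion is confined to a *mesh*, whose cells then decouple. Their control of the mesh relies on its being one-dimensional.

We use a lazy sampler as a proof device. It shows that the conditional entropy of any set can be charged to nearby sites, with total charge bounded by the Dirichlet form. A randomly translated mesh, in any dimension, therefore holds a vanishing fraction of the entropy production. The entropy of the dynamics is then controlled by the cells, which are almost independent, and cutoff follows.

The sampler is a quasi-local evolution along a path of Gibbs measures, of the kind constructed in [YK]. Section 3 uses a circuit of local updates in the spirit of [MKS]. Comparison with a product system and with small tori comes from [LS1, LS2]. The use of a differential inequality for entropy to prove cutoff is inspired by Salez [Sa].

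## 2. Preliminaries

Constants $c,C>0$ may change from line to line and never depend on $n$. We write $D$ for relative entropy. We use the following standard facts.

**(F1) Finite energy.** Given the spins outside $A$, every configuration on $A$ has probability at least $e^{-C|A|}$.

**(F2) Entropy.** Let $\Psi(a,b)=a\log(a/b)-a+b$, so that $\Psi(a,b)\ge(\sqrt a-\sqrt b)^2$. Then $\operatorname{Ent}g=\inf_{b>0}\mathbb E\Psi(g,b)$, with optimum $b=\mathbb Eg$. In particular, $\operatorname{Var}f\le\operatorname{Ent}f^2$ for $f\ge0$.

For a function of independent inputs, entropy is at most the sum of the expected entropies in each input (tensorization). Rothaus's lemma [BGL, Lemma 5.1.4] states that, for every constant $a$,
$$\operatorname{Ent}((Z+a)^2)\le\operatorname{Ent}(Z^2)+2\mathbb EZ^2.$$

**(F3) Relaxation** [DS]. Let $\nu_t$ be the law of the dynamics from a fixed configuration. Put $g_t=\nu_t/\mu_n$ and $D(t)=D(\nu_t|\mu_n)$. Then $D(0)\le Cn^d$ and $-D'(t)\ge4\mathcal E(\sqrt{g_t})$. The worst-case distance at time $t$ is at least $\frac12e^{-\lambda_nt}$. Testing on a function of one spin gives $\lambda_n\le1$.

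A uniform log-Sobolev inequality implies
$$\lambda_n\ge c,\qquad D(t+s)\le e^{-cs}D(t),\qquad \|g_t-1\|_\infty\le\tfrac14\ \text{ for }t\ge C\log n.$$

**(F4) Finite speed.** Let $Y_t$ be the dynamics on a torus or in a finite volume containing $B_w(x)$ as an embedded cube. Let $Y_t^w(x)$ be the spin at $x$ obtained by using only the clocks in $B_{w-2R}(x)$. It is a function of the initial spins and updates in $B_w(x)$, and this function does not depend on the surrounding system. There is $c_0>0$ with
$$\mathbb P(Y_t(x)\ne Y^w_t(x))\le Ce^{-cw}\qquad(t\le c_0w).$$
Indeed, a discrepancy requires a time-ordered chain of $j=\lfloor w/2R\rfloor-2$ updates, each within distance $2R$ of the next and ending at $x$. This has probability at most $(|\Lambda_{2R}|t)^j/j!$.

**(F5) Hellinger distance.** Put $\operatorname{Hel}^2(p,p')=\sum(\sqrt p-\sqrt{p'})^2$. This quantity is convex, decreases under taking marginals, and is at most $\chi^2(p|p')$. The affinity $\sum\sqrt{pp'}=1-\frac12\operatorname{Hel}^2(p,p')$ is multiplicative over products and is at least $1-\|p-p'\|$. If $p\le4p'$, then
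$$D(p|p')\le\chi^2(p|p')\le9\operatorname{Hel}^2(p,p').$$

The next lemma is a classical kind of implication from temporal to spatial mixing; compare [SZ].

**Lemma 4.** (i) If $t_n(1/4)=o(n)$, then $\phi\in\mathcal W$.

(ii) A uniform log-Sobolev inequality on tori implies (1). The constants depend only on the log-Sobolev constant, on $d,q,R$, and on a bound for $\|\phi\|_\infty$.

*Proof.* (i) Run the dynamics in $\Lambda_{2r}$ from its stationary law $\mu^\tau_{\Lambda_{2r}}$ for time $c_0r$. By (F4), its marginal on $\Lambda_r$ is within $o(1)$ of that of the dynamics on $\mathbb T_{4r+1}$ from the same start. The latter is within $o(1)$ of the marginal of $\mu_{4r+1}$, uniformly in the start. Hence $\delta_\phi(r,2r)\to0$.

(ii) We may assume $w$ is large. Split $A$ into classes by linking points at distance at most $2w$, and put $t=c_0w$. From a fixed start, the restrictions of $Y_t^w$ to distinct classes are independent.

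The $w$-neighbourhood of a class fits in a torus of side $n=2w|A|+1$. By (F3), (F4) and Pinsker's inequality, the law of $Y^w_t$ on that class is within $C|A|e^{-cw}+Cn^{d/2}e^{-ct}$ of a marginal of $\mu_n$. So the law of $Y_t$ on $A$ is within $C|A|^{d+2}e^{-cw}$ of a law that depends on neither the start nor $\tau$. Start from $\mu_\Lambda^\tau$, and use $\min(1,y)\le y^{1/(d+2)}$ to obtain (1). ∎

## 3. Weak mixing is an open condition

Put $m=4(d+1)^2$.

**Lemma 5.** Every $\phi\in\mathcal W$ has a neighbourhood contained in $\mathcal W$ on which $\delta_\psi(R,s)\le Cs^{-m}$ for all $s\ge1$, uniformly in $\psi$.

*Proof.* Suppose $\delta_\phi(r,Kr)\to0$, and let $0<\epsilon\le1$. Consider all families $\psi=(\psi_x)$, not necessarily translation invariant, where $\psi_x$ depends on $B_R(x)$ and $\|\psi_x-\phi_x\|_\infty\le\epsilon$. Let $\Delta(r,L)$ be the supremum of $\delta_\psi(r,L)$ over these families.

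The function $\Delta$ increases in $r$ and decreases in $L$. If $f$ depends on $\Lambda_r\subset\Lambda_L$, then $E_{\Lambda_L}f$ depends on $\Lambda_{L+2R}$ and has oscillation at most $\Delta(r,L)\operatorname{osc}f$. Therefore
$$\Delta(r,L')\le\Delta(r,L)\,\Delta(L+2R,L')\qquad(L'\ge L+2R).\tag{2}$$

Put $K'=2K+1$. For large $r$, let $s=s(r)$ be the largest integer for which $p=2s+4R+1$ satisfies $p^{d+1}\le r$. Thus $s\ge cr^{1/(d+1)}$. We claim that
$$\Delta(r,K'r)\le\delta_\phi(2r,2Kr)+C\epsilon r^d\Delta(R,s(r)),\tag{3}$$
with $C$ independent of $\epsilon$.

Fix $\psi$. List the sites of $\Lambda_{2Kr+R}$ as $x_1,\dots,x_M$, one residue class modulo $p$ after another. Let $\pi_j^\tau$ be the Gibbs measure in $\Lambda_{K'r}$ that uses $\phi$ at $x_{j+1},\dots,x_M$ and $\psi$ elsewhere. Then $\pi_M^\tau$ is the Gibbs measure for $\psi$. In $\pi_0^\tau$, all terms meeting $\Lambda_{2Kr}$ are those of $\phi$, so
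$$\|\pi_0^\tau-\pi_0^{\tau'}\|_{\Lambda_{2r}}\le\delta_\phi(2r,2Kr).$$

Let $Q_j$ resample $B_s(x_j)\subset\Lambda_{K'r}$ using the interaction of $\pi_j^\tau$, and put $g=\psi_{x_j}-\phi_{x_j}$. The density of $\pi_{j-1}^\tau Q_j$ with respect to $\pi_j^\tau$ is $Q_je^{-g}/\pi_j^\tau[e^{-g}]$. It has mean one and oscillation at most $(e^{2\epsilon}-1)\Delta(R,s)$. Hence
$$\|\pi_0^\tau Q_1\cdots Q_M-\pi_M^\tau\|\le7\epsilon M\Delta(R,s).$$

As kernels on full configurations, the $Q_j$ do not depend on $\tau$. Updates in one residue class read disjoint cubes of side $p$, and there are $p^d$ classes. So the output of $Q_1\cdots Q_M$ on $\Lambda_r$ depends only on the input in $\Lambda_{r+p^{d+1}}\subset\Lambda_{2r}$. This proves (3).

Let $b=K'+1$ and $\theta=b^{-m}$. Choose $r_0\ge2R$ so that, for $r\ge r_0$, (3) holds and $\delta_\phi(2r,2Kr)\le\theta/2$. Put $r_j=b^jr_0$. We show by induction that $\Delta(r_j,K'r_j)\le\theta$ for all $j$, provided $\epsilon$ is small.

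Assume this for all indices below $j$. Then (2) gives $\Delta(r_0,r_i)\le\theta^i$ for $i\le j$, and hence
$$\Delta(R,s)\le(br_0/s)^m\qquad(1\le s\le r_j).\tag{4}$$
At $r=r_j$, the last term of (3) is therefore at most $C'\epsilon/r$, with $C'$ independent of $j$ and $\epsilon$. Taking $\epsilon\le\theta/(2C')$ completes the induction.

Thus (4) holds for all $s$, and (3) gives $\Delta(r,K'r)\to0$. ∎

It follows that $\mathcal H$ is open and polygonally connected, and that $\partial\mathcal H\cap\mathcal W=\emptyset$. With Lemma 4(i), this proves the first two assertions of Theorem 2. The third will follow from Lemma 4(ii) and Theorem 1(1).

## 4. A lazy sampler localizes entropy

**Proposition 6.** Let $\phi\in\mathcal H$. For every $n$ and every $f\ge0$ on $[q]^{\mathbb T_n}$, there are numbers $e(x)\ge0$ such that
$$\operatorname{Ent}_{\mu_n}(f^2)\le\sum_xe(x)\le C\mathcal E(f).\tag{5}$$
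Moreover, for every $U\subset\mathbb T_n$ and every $w\ge C\log n$,
$$\mu_n[\operatorname{Ent}_Uf^2]\le2\sum_{x\in U^{+w}}e(x).\tag{6}$$

Since $\mathcal E(|f|)\le\mathcal E(f)$, (5) gives Theorem 1(1). The rest of this section proves the proposition.

### 4.1 The sampler

Choose a piecewise linear path $(\phi^u)_{0\le u\le1}$ in $\mathcal H$ from $0$ to $\phi$. Write $\mu^u$ and $E^u_A$ for its Gibbs measures on $\mathbb T_n$ and their conditional expectations. Put $\mu=\mu^1$ and $J=\sup_u\operatorname{osc}\dot\phi^u$, where the dot denotes the $u$-derivative. Define
$$a_r=e^{-r}+2J\sup_u\delta_{\phi^u}(R,r-2R-2).$$
By Lemma 5 and compactness, $a_r\le C(1+r)^{-m}$.

For $0\le r\le\lfloor n/2\rfloor$, with $B_{-1}(x)=\emptyset$, let
$$h^u_{x,r}=E^u_{B_{r-1}(x)}\dot\phi^u_x-E^u_{B_r(x)}\dot\phi^u_x.$$
This function depends only on the *footprint* $B_{r+2R}(x)$. It satisfies
$$E^u_{B_r(x)}h^u_{x,r}=0,\qquad \sum_{x,r}h^u_{x,r}=\partial_u\log\mu^u,\qquad |h^u_{x,r}|\le a_r/2.\tag{7}$$
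The second identity is a telescoping sum. For the bound, note that $|h^u_{x,r}|\le\operatorname{osc}E^u_{B_{r-1}(x)}\dot\phi^u_x$. This oscillation decreases with the radius, and at radius $r-2R-2$ the conditional law is the same as in $\mathbb Z^d$.

At $u=0$, start from independent uniform spins. Each *type* $(x,r)$ rings at the points of an independent Poisson process of rate $a_r$ on $[0,1]$. At a ring at time $u$, resample $B=B_r(x)$ under $\mu^u$ with probability
$$p(\sigma)=\tfrac12-h^u_{x,r}(\sigma)/a_r\in[0,1],$$
and otherwise do nothing. The kernel of a ring is thus
$$P(\sigma,\sigma')=(1-p(\sigma))\mathbf 1_{\sigma=\sigma'}+p(\sigma)\,\mu^u(\sigma'\mid\sigma_{B^c}).$$
Realize it by a uniform mark $\xi$ and a map $F(\sigma,\xi)$ that reads only the footprint and changes only $B$.

The output $X$ at $u=1$ is a function of finitely many independent *inputs*. The inputs *at $x$* are the initial spin at $x$ and, for each $r$, the marked process of rings of type $(x,r)$.

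### 4.2 Running the sampler backwards

For each ring define
$$\hat P(\sigma',\sigma)=\frac{\mu^u(\sigma)P(\sigma,\sigma')}{\mu^u(\sigma')}=(1-p(\sigma'))\mathbf 1_{\sigma=\sigma'}+p(\sigma)\,\mu^u(\sigma\mid\sigma'_{B^c}).$$
By (7), its total mass is $1+h^u_{x,r}(\sigma')/a_r\le2$.

Take $X\sim\mu$. Independently, take a marked Poisson process $\Pi$ of *proposals*, with rate $2a_r$ for type $(x,r)$. Run from $u=1$ down to $u=0$, starting at $X$. At a proposal, in state $\sigma'$, do the following.

- With probability $\hat P(\sigma',\sigma)/2$, declare a ring and move to $\sigma$. Draw its mark $\xi$ uniformly subject to $F(\sigma,\xi)=\sigma'$.
- With the remaining probability, discard the proposal.

These choices are made using only the proposal's own mark and the spins in its footprint.

**Lemma 7.** The forward and backward constructions give the same joint law to the trajectory and the marked rings. In particular, the forward output has law $\mu$.

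*Proof.* Consider rings of types $(x_i,r_i)$ at times $u_1<\dots<u_k$, with successive states $\sigma_0,\dots,\sigma_k$. Put $u_0=0$, $u_{k+1}=1$ and $a=\sum_{x,r}a_r$. The forward density is
$$\mu^0(\sigma_0)\,e^{-a}\prod_{i=1}^ka_{r_i}P_i(\sigma_{i-1},\sigma_i).$$
By (7), the total backward ring rate in state $\sigma$ is $a+\partial_u\log\mu^u(\sigma)$. So the backward density is
$$\mu^1(\sigma_k)\,e^{-a}\prod_{i=0}^k\frac{\mu^{u_i}(\sigma_i)}{\mu^{u_{i+1}}(\sigma_i)}\ \prod_{i=1}^ka_{r_i}P_i(\sigma_{i-1},\sigma_i)\frac{\mu^{u_i}(\sigma_{i-1})}{\mu^{u_i}(\sigma_i)}.$$
This telescopes to the forward density. Given these data, the marks have the same law in both constructions. ∎

We work on the backward probability space from now on. There, **the rings form a subset of a Poisson process that is independent of the output $X$.**

Given some proposals, define the *cone* of a set $A$ as follows. Start with $A$ and go through the proposals in order, adding each footprint that meets the current set. Increasing time gives the forward cone, and decreasing time gives the backward cone. The cone of $A$ is the union of the cones of its points, and it grows if proposals are added.

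Let $\operatorname{rad}(y)$ be the largest distance from $y$ to a point of its cone in $\Pi$, for either choice of direction.

**Lemma 8.** Let $G$ be increasing and submultiplicative, with $G(0)=1$. Then
$$\mathbb E\,G(\operatorname{rad}(y))\le e^\kappa,\qquad\text{where }\ \kappa=\sum_{r\ge0}2a_r|\Lambda_{r+2R}|^2G(2r+4R).$$

*Proof.* Every point of the cone ends a chain $y=z_0,\dots,z_j$ in which $z_{i-1}$ and $z_i$ lie in the footprint of the $i$th of $j$ time-ordered proposals. Give the chain weight $\prod_iG(\operatorname{dist}(z_{i-1},z_i))$, which is at least $G(\operatorname{dist}(y,z_j))$. The expected total weight of chains of length $j$ is at most $\kappa^j/j!$. Sum over $j\ge0$. ∎

Since $m\ge4d+4$, we obtain
$$\mathbb E(1+\operatorname{rad}(y))^{2d+2}\le C.\tag{8}$$

### 4.3 Two entropy estimates

Fix $f\ge0$. For an input $i$, let $\mathcal G_i$ be generated by all the other inputs. Define
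$$e_i=\mathbb E\operatorname{Ent}(f(X)^2\mid\mathcal G_i),\qquad e(x)=\sum_{i\text{ at }x}e_i,\qquad V_j(x)=\mu[\operatorname{Var}_{B_j(x)}f].$$
Tensorization gives the first inequality in (5).

**Lemma 9.** $e(x)\le C\sum_{j\ge0}(1+j)^{-d-2}V_j(x)$.

*Proof.* First let $i=(x,r)$. Let $I$ be the event that a ring of this type occurs, and let $X^\circ$ be the forward output when all such rings are deleted. Form the forward cone of $B_r(x)$ using the rings of the other types. Let $\rho\ge r$ be the least integer such that $B_\rho(x)$ contains this cone.

Both $X^\circ$ and $\rho$ are $\mathcal G_i$-measurable. Induction over the rings shows that $X=X^\circ$ outside $B_\rho(x)$. Put
$$w_j=f-E_{B_j(x)}f,\qquad v_j=\operatorname{Var}_{B_j(x)}f,\qquad Z=f(X)-f(X^\circ).$$
Then $v=v_\rho(X)=v_\rho(X^\circ)$ is $\mathcal G_i$-measurable. Also $Z=w_\rho(X)-w_\rho(X^\circ)$, and $Z=0$ outside $I$. By (F1),
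$$Z^2\le4e^{C(1+\rho)^d}v.$$

Conditionally on $\mathcal G_i$, apply Rothaus's lemma, and then the variational formula in (F2) with $b=a_rv$. (If $v=0$, then $Z=0$ and the conditional entropy vanishes.) Since $\log(1/a_r)\le r\le\rho$, this gives
$$e_i\le C\,\mathbb E[(1+\rho)^dZ^2]+a_r\mathbb Ev.$$

Next, $Z^2\le2\cdot\mathbf 1_I\,(w_\rho(X)^2+w_\rho(X^\circ)^2)$. The event $I$ is independent of $\mathcal G_i$, and $X=X^\circ$ on $I^c$. Hence
$$\mathbb E[\mathbf 1_I(1+\rho)^dw_\rho(X^\circ)^2]=(e^{a_r}-1)\,\mathbb E[\mathbf 1_{I^c}(1+\rho)^dw_\rho(X)^2].$$
As $e^{a_r}-1\le Ca_r$, we conclude that
$$e_i\le C\,\mathbb E\big[(\mathbf 1_I+a_r)(1+\rho)^d\,(w_\rho^2+v_\rho)(X)\big].$$

Define $I^*$ and $\rho^*$ like $I$ and $\rho$, with proposals in place of rings. Then $I\subset I^*$ and $\rho\le\rho^*$. Moreover $I^*$, $\rho^*$ and $X$ are independent, and $\mathbb P(I^*)\le2a_r$. Using $\mathbf 1_{\rho=j}\le\mathbf 1_{\rho^*\ge j}$, we get
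$$e_i\le Ca_r\sum_j(1+j)^d\,\mathbb P(\rho^*\ge j)\,V_j(x).$$
We have $1+\rho^*\le(1+r)\max_{y\in B_r(x)}(1+\operatorname{rad}(y))$. So (8) and Markov's inequality give
$$\mathbb P(\rho^*\ge j)\le C(1+r)^{3d+2}(1+j)^{-2d-2}.$$
Now sum over $r$, using $\sum_ra_r(1+r)^{3d+2}\le C$.

If $i$ is the initial spin at $x$, let $I$ be the event that this spin differs from $1$, and obtain $X^\circ$ by resetting it to $1$. The same argument applies with $r=0$, with $1$ in place of $a_r$, with $q-1$ in place of $e^{a_r}-1$, and with $I^*$ the sure event. ∎

**Lemma 10.** Let $U\subset U'\subset\mathbb T_n$, and let $\Gamma$ be the event that the backward cone of $U$ in $\Pi$ lies in $U'$. Then
$$\mathbb P(\Gamma)\,\mu[\operatorname{Ent}_Uf^2]\le\sum_{x\in U'}e(x).$$

*Proof.* Let $b$ be the conditional expectation of $f(X)^2$ given the inputs at sites outside $U'$. By tensorization,
$$\mathbb E\Psi(f(X)^2,b)\le\sum_{x\in U'}e(x).$$

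Fix $\Pi\in\Gamma$, and compare backward runs from two values of $X$ that agree outside $U$. The runs always agree outside the current cone. A proposal centred outside $U'$ has a footprint that misses the current cone, since otherwise its centre would join the cone. Such a proposal has the same outcome in both runs. The initial spins outside $U'$ also agree.

So for this $\Pi$, the variable $b$ is a function of $X_{U^c}$. Given $\Pi$, the law of $X$ is $\mu$. The variational formula now gives
$$\mathbb E[\Psi(f(X)^2,b)\mid\Pi]\ge\mu[\operatorname{Ent}_Uf^2]\quad\text{on }\Gamma.$$
Since $\Psi\ge0$, the lemma follows. ∎

### 4.4 Proof of Proposition 6

Put $S=\sum_xe(x)$, which is finite, and $V_j=\sum_xV_j(x)$, which increases with $j$.

By (8) and a union bound, there is a constant $j_0$ such that, for every $j$, the backward cone of $B_j(x)$ lies in $B_{2j+j_0}(x)$ with probability at least $\frac12$. Apply Lemma 10 and $\operatorname{Var}f\le\operatorname{Ent}f^2$, and sum over $x$. This gives
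$$V_j\le C(1+j)^dS.$$
Insert this bound in Lemma 9 for $j>j_1$:
$$S\le CV_{j_1}+CS\sum_{j>j_1}(1+j)^{-2}.$$
Choose the constant $j_1$ so that the last term is at most $S/2$. By (F1), boxes of the fixed radius $j_1$ satisfy a Poincaré inequality uniformly in their boundary conditions. Hence $V_{j_1}\le C\mathcal E(f)$, which proves (5).

The same proof, with the same constants, applies to every initial segment of the path after linear reparametrization. So the log-Sobolev inequality holds uniformly for all $\phi^u$. Lemma 4(ii) then improves the bound on the rates to $a_r\le Ce^{-cr}$.

Lemma 8, with $G(j)=e^{c'j}$ and $c'$ small, now gives $\mathbb P(\operatorname{rad}(y)>w)\le Ce^{-c'w}$. For $w\ge C\log n$, the backward cone of any $U$ therefore lies in $U^{+w}$ with probability at least $\frac12$. Lemma 10 gives (6). ∎

Theorem 1(1) and Theorem 2 are now proved.

## 5. The mesh and cutoff

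Fix $\phi\in\mathcal H$. Let $\ell$ be a large integer and put $L=\ell^3$. Call $n$ *admissible* if $\ell^4\le n\le e^{\sqrt\ell}$.

The symbol $\eta$ denotes any error of size $O(e^{-c\ell})$, uniformly over admissible $n$, initial configurations and times $t\le c_0\ell$. Such an error keeps this form after taking a square root or multiplying by a fixed power of $n$.

We write $\mu=\mu_n$, and $\nu_{t,B}$ and $\mu_B$ for marginals on $B$. A *small box* is a box with at most $2L$ sites along each side.

### 5.1 Small boxes

**Lemma 11.** Let $\mathcal B$ be a family of small boxes at mutual distances greater than $2\ell$, with union $W$. For $t\le c_0\ell$,
$$\Big\|\nu_{t,W}-\bigotimes_B\nu_{t,B}\Big\|\le\eta,\qquad\mu_W\ge(1-\eta)\bigotimes_B\mu_B,\tag{9}$$
and
$$D(\nu_{t,W}|\mu_W)\le\sum_BD(\nu_{t,B}|\mu_B)+\eta.\tag{10}$$

*Proof.* The first bound in (9) is (F4) with $w=\ell$.

The second is ratio weak mixing, as in [Al]; here is a direct proof. Fix $B$, and let
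$$S=\{y:\lfloor\ell/2\rfloor<\operatorname{dist}(y,B)\le\lfloor\ell/2\rfloor+2R\}.$$
Let $\xi$, $\zeta$ and $\tau$ denote configurations on $B$, on $S$ and outside $B^{+\ell}$, respectively. Let $p_{\xi\tau}$ be the conditional law of $\zeta$. By (1), applied in $B^{+\ell}\setminus B$, any two of these laws have affinity at least $1-\eta$.

The Markov property gives
$$\mu(\xi,\zeta,\tau)\,\mu(\xi',\zeta,\tau')=\mu(\xi,\zeta,\tau')\,\mu(\xi',\zeta,\tau).$$
Take square roots and sum over $\zeta$. The affinity on the left is at most $1$, and that on the right is at least $1-\eta$. Thus
$$\mu(\xi,\tau)\,\mu(\xi',\tau')\ge(1-\eta)^2\mu(\xi,\tau')\,\mu(\xi',\tau).$$
Summing over $\xi'$ and $\tau'$ gives $\mu(\xi,\tau)\ge(1-\eta)^2\mu(\xi)\mu(\tau)$. Apply this to the boxes one at a time to finish (9).

Write $H$ for Shannon entropy. By the second bound in (9),
$$D(\nu_{t,W}|\mu_W)\le\sum_BD(\nu_{t,B}|\mu_B)+H\Big(\bigotimes_B\nu_{t,B}\Big)-H(\nu_{t,W})+\eta.$$
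The two laws in the entropy difference are within $\eta$ in total variation, on a set of size at most $q^{n^d}$. By Fano's inequality, this difference is again of the form $\eta$. ∎

**Lemma 12.** There is $t_*=O(\log\ell)$ such that $\nu_{t,B}\le4\mu_B$ for all $t\ge t_*$, all small boxes $B$, all admissible $n$ and all starts.

*Proof.* Let $n_*=L^{d+1}$ and $t_*=C\log n_*$. If $n\le n_*$, use (F3).

If $n>n_*$, compare with the dynamics on $\mathbb T_{n_*}$ at time $t_*$, using (F4) with $w=\lfloor n_*/4\rfloor$. The error on $B$ is at most $CL^de^{-cn_*}$. This is much smaller than $e^{-CL^d}$, which is a lower bound for every probability under $(\mu_{n_*})_B$. So (F3) gives, for every start,
$$\tfrac12(\mu_{n_*})_B\le\nu_{t_*,B}\le2(\mu_{n_*})_B.$$
Both $\mu_B$ and $\nu_{t,B}$, for $t\ge t_*$, are mixtures of these laws. ∎

### 5.2 The entropy is controlled by the cells

Partition $\mathbb Z/n\mathbb Z$ into arcs of lengths between $L$ and $2L$, and delete the first $3\ell$ points of each arc. Products of the remaining arcs are the *cells*. The complement $U$ of their union is the *mesh*. It satisfies
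$$|U^{+\ell}|\le5d\,\ell^{-2}n^d.$$
For $z\in\mathbb T_n$, let $\mathcal B_z$ be the family of cells translated by $z$, and let $W_z$ be its union.

**Proposition 13.** For every admissible $n$, every start and $t_*\le t\le c_0\ell-1$,
$$D(t+1)\le9\max_{s\in[t,t+1]}\ \max_z\sum_{B\in\mathcal B_z}\operatorname{Hel}^2(\nu_{s,B},\mu_B)+\eta.\tag{11}$$

*Proof.* Let $s\in[t,t+1]$. For each $z$, the chain rule gives
$$D(s)=D(\nu_{s,W_z}|\mu_{W_z})+\mu[\operatorname{Ent}_{U+z}g_s].$$
By (10), Lemma 12 and (F5), the first term is at most a number $M$, independent of $s$ and $z$, of the form on the right of (11).

For the second term, apply (6) with $f=\sqrt{g_s}$ and $w=\ell$. This is allowed because $\log n\le\sqrt\ell$. The numbers $e(x)$ do not depend on $z$. Averaging over $z$, and using (5) and (F3), we obtain
$$\frac1{n^d}\sum_z\mu[\operatorname{Ent}_{U+z}g_s]\le\frac{2|U^{+\ell}|}{n^d}\sum_xe(x)\le\frac C{\ell^2}\,\mathcal E(\sqrt{g_s})\le-\frac{D'(s)}\ell.$$
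Thus $D'\le-\ell(D-M)$ on $[t,t+1]$. It follows that
$$D(t+1)\le M+e^{-\ell}D(t)\le M+Cn^de^{-\ell}.\qquad∎$$

### 5.3 The location: proof of Theorem 1(2)

Let $Q$ be a cube of side $2L$, and define
$$\gamma_n(t)=\max_{\text{start}}\operatorname{Hel}^2(\nu_{t,Q},\mu_Q).$$
By convexity and the Markov property, $\gamma_n$ is non-increasing. Every cell lies in a translate of $Q$, so (11) gives
$$\max_{\text{start}}D(t+1)\le9n^d\gamma_n(t)+\eta.\tag{12}$$

If $n$ and $k$ are both admissible, then
$$|\gamma_n(t)-\gamma_k(t)|\le\eta.\tag{13}$$
Indeed, (F4) compares the evolving marginals for starts that agree on $Q^{+\ell}$, and (1) compares the stationary marginals.

Now let $n$ be large and put $\ell=\lceil\log^2n\rceil$. Take any integer $k\in[\ell^4,\ell^8]$. Both $n$ and $k$ are admissible. We claim that
$$\ell^{-C}e^{-2\lambda_kt}\le\gamma_n(t)\le\ell^Ce^{-2\lambda_kt}\qquad(t_*\le t\le\ell^{3/4}).\tag{14}$$

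On $\mathbb T_k$, (F3) and Pinsker's inequality give $\max_{\text{start}}D(t+1)\ge\frac12e^{-2\lambda_k(t+1)}$. Together with (12) for $k$, this gives the lower bound for $\gamma_k$.

For the upper bound, the $\chi^2$ distance on $\mathbb T_k$ is at most $1$ at time $C\log k$, and decays at rate $2\lambda_k$ afterwards. Before that time, use $\gamma_k\le2$. Finally, (13) transfers both bounds to $\gamma_n$. All errors $\eta$ are absorbed because $\lambda_kt\le\ell^{3/4}$. This proves (14).

For a large constant $C_1$, put
$$t_\pm=\frac{d\log n\pm C_1\log\ell}{2\lambda_k}.$$
Since $c\le\lambda_k\le1$, both times lie in the range of (14). By (12), (14) and Pinsker's inequality, the worst-case distance at time $t_++1$ tends to $0$.

For the lower bound, place $M=\lfloor n/3L\rfloor^d$ translates of $Q$ at mutual distances at least $L$. Choose a start that copies a maximizer for $\gamma_n(t_-)$ on the $\ell$-neighbourhood of each translate. By (F4), each translate has squared Hellinger distance at least $\gamma_n(t_-)-\eta$ from equilibrium at time $t_-$. By (9) and (F5),
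$$\|\nu_{t_-}-\mu\|\ge1-\exp\big(-\tfrac12M\gamma_n(t_-)\big)-\eta.$$
This tends to $1$ by (14), if $C_1$ is large.

Hence, for each fixed $\varepsilon$ and all large $n$, uniformly in $k\in[\ell^4,\ell^8]$,
$$\Big|t_n(\varepsilon)-\frac{d\log n}{2\lambda_k}\Big|\le C\log\ell.\tag{15}$$

Every large integer $\ell$ equals $\lceil\log^2n\rceil$ for some $n$. Comparing two values of $k$ in (15) therefore gives
$$|\lambda_k-\lambda_{k'}|\le C\ell^{-1/2}\log\ell\qquad(k,k'\in[\ell^4,\ell^8]).$$
Apply this to $\ell,\ell^2,\ell^4,\dots$. Consecutive intervals share an endpoint, and the errors are summable. So $\lambda_k$ converges to some $\lambda\ge c$, and $|\lambda_{\ell^4}-\lambda|\le C\ell^{-1/2}\log\ell$. Substituting in (15) proves Theorem 1(2). ∎

### 5.4 The window: proof of Theorem 1(3)

Keep $\ell=\lceil\log^2n\rceil$ and let $t=t_n(1-\varepsilon)$. By Theorem 1(2), $t_*\le t\le c_0\ell-1$ for large $n$.

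Fix any start, any $s\in[t,t+1]$ and any $z$. We have $\|\nu_s-\mu\|\le1-\varepsilon$. By (9), for large $n$ the products $\bigotimes_{B\in\mathcal B_z}\nu_{s,B}$ and $\bigotimes_{B\in\mathcal B_z}\mu_B$ are at distance at most $1-\varepsilon/2$. Their affinity is therefore at least $\varepsilon/2$, and (F5) gives
$$\sum_{B\in\mathcal B_z}\operatorname{Hel}^2(\nu_{s,B},\mu_B)\le2\log(2/\varepsilon).$$

Proposition 13 now yields
$$D(t+1)\le18\log(2/\varepsilon)+1.$$
By (F3), after a further time $C\log(1/\varepsilon)$ the relative entropy is at most $2\varepsilon^2$. By Pinsker's inequality, the total variation distance is then at most $\varepsilon$. The start was arbitrary, so Theorem 1(3) follows. ∎
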